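# Quasistatic droplets with a critical percolation front

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hele-Shaw flow through a pore network on $\mathbb Z^d$, $d\ge2$, whose throats have independent random capillary entry pressures. At large scales the flow obeys a Richards equation in which the saturation is the percolation probability and the permeability is the conductivity of the infinite cluster. The wet region converges almost surely in Hausdorff distance. Its front settles at the percolation threshold and has a width between two powers of the system size. The difficulty is that the fluid moves in a domain which is critical at the free boundary, where ellipticity is lost. We handle this with a Harnack-type inequality for near-critical clusters and a De Giorgi iteration on the wet volume.

## 1. Introduction

Attach independent random thresholds $\tau_{xy}>0$ to the edges of $\mathbb Z^d$, $d\geq 2$, and for $v:\mathbb Z^d\to\mathbb R$ put
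$$J[v](x,y)=(v(y)-\tau_{xy})^+-(v(x)-\tau_{xy})^+,\qquad \mathcal Lv(x)=\sum_{y\sim x}J[v](x,y).$$
Given a compact inlet $K\subset\mathbb R^d$, let $K_N=NK\cap\mathbb Z^d$. We study a pressure $u\ge0$ and a filling fraction $m\in[0,1]$ solving the free boundary problem
$$\begin{cases}\partial_tm=\mathcal Lu,\quad u(1-m)=0&\text{in }\mathbb Z^d\setminus K_N,\\ u=m=1&\text{on }K_N,\\ m=\mathbf 1_{K_N}&\text{at }t=0.\end{cases}\tag{1.1}$$
The droplet is the wet set $W_t=\{m(\cdot,t)>0\}$.

At pressure $s$ the fluid can use only the edges with $\tau<s$, which form a Bernoulli percolation. Let $\theta(s)$ be the density of its infinite cluster, $\sigma(s)$ its effective conductivity, and $s_c$ the critical level. We prove (Theorem 2.4) that under diffusive scaling (1.1) converges almost surely to
$$\begin{cases}\partial_t\theta(\bar u)=\operatorname{div}(\sigma(\bar u)\nabla\bar u)&\text{in }\mathbb R^d\setminus K,\\ \bar u=1&\text{on }K,\\ \bar u=s_c&\text{in }\mathbb R^d\setminus K\text{ at }t=0,\end{cases}\tag{1.2}$$
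and that $N^{-1}W_{N^2t}$ converges in Hausdorff distance to the support of $\bar u(\cdot,t)-s_c$. Theorem 2.5 describes the front below the macroscopic scale.

### 1.1. Motivation

Vertices are pores of unit volume, edges are throats, and $\tau$ is the pressure needed to push a meniscus through a throat. When both pressures exceed $\tau$, the flux is their difference (Poiseuille's law). When the downstream pore is still filling, the flux is the excess of the upstream pressure over $\tau$ (Washburn's law). The displaced phase is inviscid and is never trapped, as when mercury enters an evacuated rock. Thus (1.1) is an order-preserving variant of the drainage networks of Lenormand, Touboul and Zarcone [LTZ], with capillary number of order $1/N$.

If $\tau\in\{0,\infty\}$, then (1.1) is a lattice Hele-Shaw problem with Neumann obstacles. Guillen and Kim [GK] homogenized a continuum problem of this type, with uniform convergence of the free boundaries, for bounded, separated, Lipschitz obstacles. Their stated aim was to understand free boundaries in very irregular random geometry, and they proposed carrying De Giorgi's method over to percolation. Capillarity raises this question in a severe form. The solution selects its own domain, and at the free boundary that domain is a critical percolation cluster.

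### 1.2. Background and contributions of this work

*Homogenization of free boundaries.* Kim and Mellet [KM] and Guillen and Kim [GK] integrate in time to obtain an obstacle problem, and prove quadratic non-degeneracy using barriers. For (1.1) time integration gives no closed equation, and the estimates behind the barriers degenerate at the front. Capillary barriers between rock types have been homogenized in periodic layered media [DMP, Sch], starting from Darcy-scale equations.

*Percolation and growth models.* On a fixed supercritical cluster there are heat kernel bounds [Ba], large-scale regularity [AD], and a shape theorem for internal DLA [Sh, DLYY]. Invasion percolation, the model of drainage without viscosity, is known to select the critical point [CCN]. Nolin [No] analyzed the planar front when the percolation parameter is a prescribed function of position.

*The percolation theory of drainage.* The prediction that saturation and permeability are given by $\theta$ and $\sigma$ goes back to [dGG, LSD]. Wilkinson [Wi] argued that viscosity confines the fractal fingers to a layer whose width is a power of the capillary number. The exponent has been debated [XYS, La]. We know of no earlier proof, for a dynamic pore network, of a limit shape or of power bounds on this layer.

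*Contributions of this work.* For (1.1) we prove the constitutive laws, the limit shape, the criticality of the front, and upper and lower power bounds on its width. The main new step is a non-degeneracy estimate valid at every wet site, including the tips of the fingers.

The one deep input is polynomial decay of the critical one-arm probability. It is well established for $d=2$ and $d\ge11$. For $3\le d\le10$ we rely on a recent preprint of Feng [Fe]. We work on the lattice only, and we obtain neither the exact width exponent nor a rate of convergence.

### 1.3. Outline of the paper

Section 2 constructs the solution and states the results. Section 3 contains the elliptic estimates, and Section 4 the free boundary estimates. Sections 5 and 6 prove convergence, using the identification of the flux in Section 7. The percolation estimates are proved in Appendix A.

## 2. Free boundary problems in random pore networks

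### 2.1. Random pore networks

**Assumption 1.** The thresholds are i.i.d. with values in $(0,1)\cup\{\infty\}$. On $(0,1)$ their law has a density lying between two positive constants. Moreover $\mathbb P(\tau<1)>p_c$, the critical probability of bond percolation on $\mathbb Z^d$.

**Assumption 2.** $K$ is the closure of a bounded, connected Lipschitz domain.

Constants $c,C$ may depend on $d$, $K$ and the law of $\tau$. Distances are measured in the sup norm. We write $\Lambda_r(x)$ for the lattice cube of radius $r$ about $x$, $\partial\Lambda_r(x)$ for its outer layer, and $\Lambda_r=\Lambda_r(0)$. Paths are self-avoiding.

For a lattice function $f$, put $f^N(x)=f(\lfloor Nx\rfloor)$ and $\nabla_if(x)=f(x+e_i)-f(x)$. An antisymmetric edge function $j$ is viewed as the vector field $j_i(x)=j(x,x+e_i)$, so that $\sum\varphi\,\mathcal Lv=-\sum J[v]\cdot\nabla\varphi$. Its $\ell^p$ norm over the edges inside a set $B$ is $\|j\|_{p,B}$.

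An edge is *$s$-open* if $\tau<s$. Let $\mathcal C_s$ be the set of vertices in infinite $s$-open clusters, and let $\theta(s)=\mathbb P(0\in\mathcal C_s)$. Define $s_c\in(0,1)$ by $\mathbb P(\tau<s_c)=p_c$.

**Theorem 2.1** ([Gr, Ch. 11] for $d=2$; [KN, FH] for $d\ge11$; [Fe, Theorem 1] for $d\ge3$). *There is $\alpha\in(0,1)$ such that critical bond percolation satisfies $\pi(n):=\mathbb P_{p_c}(0\leftrightarrow\partial\Lambda_n)\le Cn^{-\alpha}$ for all $n\ge1$.*

In particular $\theta(s_c)=0$. By standard results [Gr], $\theta$ is then continuous, and it is strictly increasing on $[s_c,1]$. Set
$$\sigma(s)=\inf_w\ \mathbb E\sum_{i=1}^d\mathbf 1_{\{\tau_{0e_i}<s\}}\big(\delta_{i1}+\nabla_iw(0)\big)^2,\qquad\Phi(s)=\int_0^s\sigma,\tag{2.1}$$
where $w$ ranges over bounded stationary fields. We will see in Section 7 that $\sigma=0$ on $[0,s_c]$.

We use the ergodic theorem in the following form [JKO, Ch. 7]. If $f$ is stationary and $\mathbb E|f|^p<\infty$ with $1\le p<\infty$, then almost surely $f^N\rightharpoonup\mathbb Ef$ in $L^p_{\rm loc}$.

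### 2.2. Solutions of the free boundary problem

Let $S\supset K_N$ be finite. Let $u^S$ be the pointwise infimum of all $v:\mathbb Z^d\to[0,1]$ with $v=1$ on $K_N$ and $\mathcal Lv\le0$ on $S\setminus K_N$. The function $\mathbf 1_S$ is admissible, so $u^S=0$ off $S$.

The quantity $\mathcal Lv(x)$ is continuous in $v$, nonincreasing in $v(x)$, and nondecreasing in the other values. Perron's argument therefore gives $\mathcal Lu^S=0$ on $S\setminus K_N$. Also $u^S$ increases with $S$.

Start with $S=K_N$. Set $u=u^S$ and let $\partial_tm=\mathcal Lu\ge0$ off $S$ until some pores become full. Add them to $S$ and repeat. The inflow is at most $2d|K_N|$, so this defines a solution of (1.1) for all times, with full set $S_t=\{m=1\}$. We always work with this solution. Every wet pore is full or adjacent to a full pore.

Write $J=J[u]$, and let
$$M(t)=\sum_{x\notin K_N}m(x,t),\qquad D(t)=-\sum_{x\in K_N}\mathcal Lu(x,t),$$
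so that $M'=D$. For $I=[s,s']\subset[0,1]$, the flux carried at pressures in $I$ is
$$J^I(x,y)=J[u\vee s](x,y)-J[u\vee s'](x,y)=\int_{u(x)}^{u(y)}\mathbf 1_I(\lambda)\mathbf 1_{\{\lambda>\tau_{xy}\}}\,d\lambda .$$
We also set $g_I(\lambda)=|I\cap[0,\lambda]|$.

**Lemma 2.2.**

1. *$u$ and $m$ are nondecreasing in time, and $D$ is nonincreasing.*
2. *For $s\in[0,1]$ we have $\mathcal L(u\vee s)\ge0$ off $K_N$, and $\sum|\mathcal L(u\vee s)|\le2D$.*
3. *$\|J^I\|_2^2\le|I|D$. In particular $\|J\|_2^2\le D$.*
4. *Every wet site is joined to $K_N$ by an **uphill path** $x_0,\dots,x_k$, meaning that $u(x_i)\le u(x_{i+1})$ and $\tau_{x_ix_{i+1}}<u(x_{i+1})$ for all $i$.*

*Proof.* Part 1 follows from the monotonicity of $u^S$.

For part 2, if $u(x)\ge s$ then $\mathcal L(u\vee s)(x)\ge\mathcal Lu(x)$. If $u(x)<s$, then $u\vee s$ has a minimum at $x$. This gives the sign off $K_N$. On $K_N$ we have $\mathcal Lu\le\mathcal L(u\vee s)\le0$, and the sum of $\mathcal L(u\vee s)$ over $\mathbb Z^d$ is zero.

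For part 3, $\|J^I\|_2^2\le\sum J\cdot\nabla g_I(u)=-\sum g_I(u)\mathcal Lu=|I|D$.

For part 4, a wet site outside $K_N$ has received fluid from some neighbor $y$, and by monotonicity $u(y)$ still exceeds the threshold of that edge. So we may start from a site with $u>0$. Let $Z\subset S_t$ be the set reachable from it by uphill steps, and suppose $Z\cap K_N=\emptyset$.

For $z\in Z$ and a neighbor $y\notin Z$ we have $J(z,y)\le0$. These fluxes sum to $\sum_Z\mathcal Lu=0$, so all of them vanish. Since $y\notin Z$, this forces $\tau_{zy}\ge u(z)\vee u(y)$. Then $u\mathbf 1_{Z^c}$ is admissible, contradicting the minimality of $u$. ∎

### 2.3. Main results

**Definition 2.3.** A *weak solution* of (1.2) is a function $\bar u:\mathbb R^d\times(0,\infty)\to[s_c,1]$, equal to $1$ on $K$, with the following properties. For every $T$, the function $\bar u-s_c$ has bounded support in $\mathbb R^d\times(0,T)$, and $\Phi(\bar u)\in L^2(0,T;H^1(\mathbb R^d))$. For every $t>0$,
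$$\int\theta(\bar u(\cdot,t))\,\varphi=-\int_0^t\!\!\int\nabla\Phi(\bar u)\cdot\nabla\varphi\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^d\setminus K).\tag{2.2}$$
We write $\Omega_t$ for the essential support of $\bar u(\cdot,t)-s_c$, and $\Omega_0=K$.

**Theorem 2.4.** *Under Assumptions 1 and 2, problem (1.2) has a unique weak solution $\bar u$. Almost surely the following hold as $N\to\infty$.*

1. *For every $T$, the Hausdorff distance between $N^{-1}W_{N^2t}$ and $\Omega_t$ tends to zero uniformly for $t\in[0,T]$.*
2. *The droplet is locally the infinite cluster at the macroscopic pressure: for every $t>0$,*
$$\int_{\mathbb R^d\setminus K}\big|\mathbf 1\{\lfloor Nx\rfloor\in W_{N^2t}\}-\mathbf 1\{\lfloor Nx\rfloor\in\mathcal C_{\bar u(x,t)}\}\big|\,dx\to0 .$$
*Moreover $m^N(\cdot,N^2t)\rightharpoonup\theta(\bar u(\cdot,t))$ in $L^2(\mathbb R^d\setminus K)$.*
3. *For every $t>0$, we have $\mathbf 1_{W_{N^2t}}^N\,\big(u^N(\cdot,N^2t)-\bar u(\cdot,t)\big)\to0$ in $L^1$, and $NJ^N(\cdot,N^2t)\rightharpoonup\nabla\Phi(\bar u(\cdot,t))$ in $L^2$.*

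To examine the front at an integer scale $r$, we use the dry cubes of radius $r$ that touch the droplet. With $W=W_{N^2t}$, let
$$\Gamma_r=\{y\in\mathbb Z^d:\operatorname{dist}(y,W)=r+1\},\qquad h_r(y)=\max_{\Lambda_{2r}(y)}u .$$

**Theorem 2.5.** *There are constants $a,b,c,\kappa,C_0>0$, and for each $T$ a constant $c_T>0$, with the following property. Let $0<t_0<T$. Almost surely, for all large $N$:*

1. *For $t\le T$, every $x\in W$ and every integer $1\le n\le N$,*
$$|W\cap\Lambda_n(x)|\ge c_T\,(n/N)^\kappa\,n^d.$$
2. *For $t\in[t_0,T]$ and $(\log N)^{C_0}\le r\le N^{1/(4d+4)}$, all but a fraction $N^{-1/2}$ of the points $y\in\Gamma_r$ satisfy*
$$|h_r(y)-s_c|\le2r^{-a},\qquad|W\cap\Lambda_{2r}(y)|\le r^{d-b}.$$
3. *For $t\in[t_0,T]$, the Hausdorff distance from $W$ to any convex set is at least $N^c$.*

Define the *width of the front* $w_N(t)$ as the scale at which the sparseness in part 2 ends. That is, $w_N(t)$ is the least $r\ge(\log N)^{C_0}$ such that $|W\cap\Lambda_{2r}(y)|>r^{d-b}$ for at least half of the points $y\in\Gamma_r$. Part 1, with $n=r-1$, shows that every $y\in\Gamma_r$ has this property when $r=\lfloor N^{1-c}\rfloor$ and $c$ is small. Hence, for large $N$,
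$$N^c\le w_N(t)\le N^{1-c}\qquad(t_0\le t\le T).$$

### 2.4. Examples

**Example 2.6** (*Uniform thresholds*). If $\tau$ is uniform on $(0,1)$, then $s_c=p_c$, and $\theta,\sigma$ are the usual percolation probability and conductivity. The model is a viscous version of invasion percolation.

**Example 2.7** (*Obstacles*). If $\mathbb P(\tau=\infty)>0$, the pore space is itself a supercritical percolation network, with arbitrarily large obstacles and dead ends. This is the lattice form of the geometry left open in [GK, §2.4].

**Example 2.8** (*A round inlet*). If $K$ is a Euclidean ball, then $\Omega_t$ is rotation invariant by uniqueness. It is connected by Lemma 2.2(4) and Theorem 2.4(1). So the limit shape is a Euclidean ball. By Theorem 2.5(3), the distance of the droplet from any ball is nevertheless polynomially large.

### 2.5. Strategy

Weak convergence cannot detect a finger of zero density, and such fingers are typical of invasion percolation. To exclude them we show that the wet volume halves as we move away from the bulk, and repeat this about $\log N$ times. The energy inequality alone charges a distance of order $N$ for each halving, which is too much.

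The gain comes from capillarity. If the droplet has small density $\rho$, its pressure exceeds $s_c$ by at most a power of $\rho$ on average, since a higher pressure would flood a supercritical cluster. Flux carried at pressures below $s_c$ stays inside small clusters. So only a thin band of pressures can move fluid far, and the distances become summable.

## 3. Elliptic regularity near criticality

### 3.1. Geometry of the clusters

The next proposition, proved in Appendix A, contains all the near-critical information we need. Fix a large constant $r_0$.

**Proposition 3.1.** *There are $a\in(0,\frac12]$, $b>0$, and a stationary integer field $X\ge r_0$ with $\mathbb P(X>r)\le Ce^{-r^c}$, such that the following hold for every $x$ and every integer $r\ge X(x)$, with $\eta=r^{-a}$.*

- **(G1)** *No $(s_c-\eta)$-open path in $\Lambda_{4r}(x)$ has diameter $r/2$ or more.*
- **(G2)** *$\mathcal C_{s_c+\eta}$ meets $\Lambda_{\sqrt r}(y)$ for every $y\in\Lambda_{4r}(x)$.*
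- **(G3)** *For $s\in[s_c+\eta,1]$, any two points of $\mathcal C_s\cap\Lambda_{4r}(x)$ are joined by an $s$-open path in $\Lambda_{5r}(x)$.*
- **(G4)** *For $s\in[s_c+\eta,1]$, every $(s+2r^{-1/2})$-open path in $\Lambda_{4r}(x)$ of diameter at least $r^{1/4}$ meets $\mathcal C_s$.*
- **(G5)** *At most $r^{d-b}$ points of $\Lambda_{2r}(x)$ are joined to $\partial\Lambda_{2r}(x)$ by an $(s_c+2\eta)$-open path.*

By Borel–Cantelli, almost surely
$$X\le(\log N)^{C_0}\quad\text{on }\Lambda_{N^2}\text{, for all large }N.\tag{3.1}$$
The rest of this section is deterministic, and time is fixed.

### 3.2. The energy inequality

**Lemma 3.2.** *Let $1\le\ell\le R$ be integers, let $\Lambda_R(x)\cap K_N=\emptyset$, and let $s\in[0,1]$. Then*
$$\|J[u\vee s]\|_{2,\Lambda_{R-\ell}(x)}^2\le C\ell^{-2}\sum_{\Lambda_R(x)}\big((u-s)^+\big)^2 .$$

*Proof.* Put $v=(u-s)^+$ and $j=J[u\vee s]$, so that $j^2\le j\nabla v$ on each edge. Take a cutoff $\zeta$ equal to $1$ on $\Lambda_{R-\ell}(x)$ and to $0$ off $\Lambda_{R-1}(x)$, with $|\nabla\zeta|\le C/\ell$. Lemma 2.2(2) gives $\sum j\cdot\nabla(\zeta^2v)\le0$.

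Let $[f]$ denote the average of $f$ over the two ends of an edge. Then $\nabla(\zeta^2v)=[\zeta^2]\nabla v+[v]\nabla\zeta^2$ and $|\nabla\zeta^2|\le2[\zeta^2]^{1/2}|\nabla\zeta|$. Cauchy–Schwarz gives $\sum[\zeta^2]j^2\le4\sum[v]^2|\nabla\zeta|^2$. ∎

### 3.3. A Harnack-type inequality

Let $E_r(x)=\|J\|_{1,\Lambda_{5r}(x)}$. Call $x$ *$r$-quiet* if $X(x)\le r\le N$ and $E_r(x)<r^{-1/2}$. For any set $B$,
$$\sum_BE_r\le Cr^d\|J\|_{1,B+\Lambda_{5r}},\qquad\sum_BE_r^2\le Cr^{2d}\|J\|_{2,B+\Lambda_{5r}}^2.\tag{3.2}$$
In particular
$$\#\{x:E_r(x)\ge r^{-1/2}\}\le Cr^{2d+1}D.\tag{3.3}$$

A small flux does not make the pressure nearly constant, because $u$ can drop sharply across a throat that is barely open. What we do have is
$$|\nabla(u\vee s)|\le|J|\quad\text{on }s\text{-open edges}.\tag{3.4}$$
This is enough to spread the maximum of $u$ over an infinite cluster.

**Lemma 3.3.** *Let $x$ be $r$-quiet, $\eta=r^{-a}$ and $h=h_r(x)$. If $h\ge s_c+2\eta$, then*
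$$u>h-\eta\quad\text{on }\ \mathcal C_{h-\eta}\cap\Lambda_{4r}(x).$$

*Proof.* Let $\delta=r^{-1/2}\le\eta$. We claim that there are $s\in[h-\delta,1]$ and $z\in\mathcal C_s\cap\Lambda_{4r}(x)$ with $u(z)\ge s+\delta$. Follow an uphill path from a point where $h$ is attained until it meets $K_N$ or $\partial\Lambda_{3r}(x)$.

Suppose it meets $K_N$. Since $r_0\le r\le N$, the interior cone property of $K$ gives a cube $\Lambda_{\sqrt r}(y)\subset K_N\cap\Lambda_{4r}(x)$. By (G2) the claim holds with $s=1-\delta$.

Otherwise the path has diameter at least $r$. As $u$ is monotone along it, it splits into at most $\delta^{-1}+1$ consecutive pieces, on each of which $u\in[\lambda,\lambda+\delta)$ for some $\lambda\in[h,1]$. One piece has diameter at least $r/(\sqrt r+1)-1\ge r^{1/4}$, and that piece is $(\lambda+\delta)$-open. By (G4) it meets $\mathcal C_s$ for $s=\lambda-\delta$. This proves the claim.

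Now let $y\in\mathcal C_s\cap\Lambda_{4r}(x)$. By (G3) and (3.4), $u(y)\vee s\ge u(z)-E_r(x)>s$. So $u(y)>s\ge h-\eta$. Since $\mathcal C_{h-\eta}\subset\mathcal C_s$, the lemma follows. ∎

Treating the cases $h\le s+\eta$ and $h>s+\eta$ separately, we obtain a useful consequence. If $x$ is $r$-quiet and $s\ge s_c+\eta$, then
$$|u(y)\vee s-h_r(x)\vee s|\le\eta\qquad\text{for }y\in\mathcal C_s\cap\Lambda_{2r}(x).\tag{3.5}$$

### 3.4. Extension from the cluster

As in [GK], we reach the Sobolev inequality through an extension. Ours is a version of the coarsening in [AD]. Fix
$$\gamma=\frac1{4d(d+3)},\qquad q=\frac2\gamma,\qquad\beta=a\gamma .$$
For an integer $r\ge r_0$ and $s=s_c+r^{-a}$, let $\hat x$ be a point of $\mathcal C_s$ nearest to $x$, and put $G_r(x)=(u(\hat x)-s)^+$. By (G2), $|\hat x-x|\le r\vee X(x)$.

**Lemma 3.4.** *Let $B$ be finite, and let $B'$ contain $\Lambda_{5(r\vee X(x))}(x)$ for all $x\in B$. Then*
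$$\sum_B|\nabla G_r|\le Cr^d\|J\|_{1,B'}+Cr^{d+1-q/2}\Big(\sum_BX^q\Big)^{1/2}\|J\|_{2,B'} .$$

*Proof.* Let $k=r\vee X(x)$. By (G3) at scale $k$ and (3.4), $|\nabla G_r(x)|\le CE_k(x)$. The sites with $X\le r$ give the first term, by (3.2).

For $k>r$, at most $k^{-q}\sum_BX^q$ sites of $B$ have $X=k$. By Cauchy–Schwarz and (3.2), they contribute at most $Ck^{d-q/2}(\sum_BX^q)^{1/2}\|J\|_{2,B'}$. Now sum over $k>r$. ∎

## 4. Weak free boundary results

### 4.1. Estimates in space

Write $Q_R=\Lambda_R(x_0)$. In the next two lemmas $n\le N$ is a large integer, $A\ge1$, and
$$Q_n\cap K_N=\emptyset,\qquad\max_{Q_n}X\le n^{1/4},\qquad\sum_{Q_n}X^q\le An^d.\tag{4.1}$$
We take integers $\ell\ge\sqrt n$ and $R\in[8\ell,n]$, and assume that at the unscaled time $t$
$$|W_t\cap Q_R|\le V:=\rho n^d,\qquad n^{-d}\le\rho\le r_0^{-1/\gamma}.\tag{4.2}$$
Put $s_-=s_c-\lfloor n^{1/4}\rfloor^{-a}$.

**Lemma 4.1** (A thin droplet has little excess pressure). *Under (4.1) and (4.2), at all times up to $t$,*
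$$\sum_{Q_{R-4\ell}}\big((u-s_-)^+\big)^2\le CA^2\,\frac n\ell\,\rho^{2\beta}V.$$

*Proof.* By monotonicity (4.2) also holds at earlier times. Let $r=\lceil\rho^{-\gamma}\rceil$ and $\eta=r^{-a}\le\rho^\beta$. Then $r_0\le r\le n^{1/4}$, so $5(r\vee X)\le\ell$ on $Q_n$.

At most $2dV$ edges of $Q_R$ carry flux. Lemma 3.2 with $s=0$ therefore gives
$$\|J\|_{2,Q_{R-\ell}}\le CV^{1/2}/\ell,\qquad\|J\|_{1,Q_{R-\ell}}\le CV/\ell.\tag{4.3}$$
Since $r^{-q/2}\le\rho$, Lemma 3.4 yields
$$\sum_{Q_{R-2\ell}}|\nabla G_r|\le CAr^{d+1}V/\ell .$$

At most $Ar^{-q}n^d\le A\rho V$ sites of $Q_n$ have $X>r$. Any other site of $Q_{R-2\ell}$ with $G_r>0$ is within distance $r$ of $W_t\cap Q_R$. So $G_r>0$ on at most $CAr^dV$ sites of $Q_{R-2\ell}$.

Let $\zeta$ be a cutoff between $Q_{R-4\ell}$ and $Q_{R-3\ell}$. The Sobolev inequality on $\mathbb Z^d$ gives $\|f\|_1\le C|\operatorname{supp}f|^{1/d}\|\nabla f\|_1$. Applied to $f=\zeta G_r$, it shows that
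$$\sum_{Q_{R-4\ell}}G_r\le CA^2r^{d+2}\rho^{1/d}\,\frac n\ell\,V.\tag{4.4}$$

Let $B=\{x\in Q_{R-4\ell}:u(x)>s_c+3\eta\}$. If $x\in B$ is $r$-quiet, Lemma 3.3 gives $G_r(x)>\eta$. By (3.2) and (4.3), at most $A\rho V+Cr^{d+1}V/\ell$ sites of $Q_{R-4\ell}$ are not $r$-quiet. Using (4.4) and $\rho^{1/d}n\ge1$, we obtain
$$|B|\le CA^2r^{d+3}\rho^{1/d}\,\frac n\ell\,V\le CA^2\,\frac n\ell\,\rho^{3/(4d)}V.$$
On the rest of $Q_{R-4\ell}$, the function $(u-s_-)^+$ is at most $4\eta$, and it vanishes at dry sites. Since $2\beta\le3/(4d)$, the lemma follows. ∎

**Lemma 4.2.** *Under (4.1) and (4.2),*
$$|W_t\cap Q_{R-8\ell}|\le CA\,\frac t{n^2}\Big(\frac n\ell\Big)^3\rho^{1+\beta}n^d .$$

*Proof.* Let $\mu=\int_0^t\mathcal L(u\vee s_-)\,dt'$, which is nonnegative on $Q_n$. On an edge with $\tau\ge s_-$ we have $J[u\vee s_-]=J$. Hence $\sum_Zm(\cdot,t)=\sum_Z\mu$ for every $s_-$-open cluster $Z\subset Q_n$, including single vertices.

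By (G1) at scale $\lfloor n^{1/4}\rfloor$, the $s_-$-open clusters that meet $Q_{R-7\ell}$ lie in $Q_{R-6\ell}$. Testing $\mu$ against a cutoff between $Q_{R-6\ell}$ and $Q_{R-5\ell}$ gives
$$\sum_{Q_{R-7\ell}}m(\cdot,t)\le\sum_{Q_{R-6\ell}}\mu\le\frac C\ell\int_0^t\|J[u\vee s_-]\|_{1,Q_{R-5\ell}}\,dt' .$$
By Cauchy–Schwarz and Lemmas 3.2 and 4.1, the integrand is at most $CA\ell^{-1}(n/\ell)^{1/2}\rho^\beta V$. Finally, every wet site is full or has a full neighbor, so $|W_t\cap Q_{R-8\ell}|\le(2d+1)\sum_{Q_{R-7\ell}}m$. ∎

**Proposition 4.3** (Non-degeneracy). *Let $\kappa=(d+2)/\beta$. For each $T$ there is $c_T>0$ with the following property. For every $H\ge1$, almost surely for large $N$, the bound in Theorem 2.5(1) holds at all wet sites of $\Lambda_{HN}$.*

*Proof.* Let $x_0$ be such a site. For $n\le\sqrt N$ the bound is trivial, since $\kappa\ge d$. If $\Lambda_{n/2}(x_0)$ meets $K_N$, it follows from the cone property. After halving $n$, we may therefore assume that $n\ge\sqrt N/3$ and $Q_n\cap K_N=\emptyset$.

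Apply the ergodic theorem to $X^q$ on the finitely many cubes $\Lambda_{2N}(Nz)$, $z\in\Lambda_{H+1}$. Together with (3.1), this gives (4.1) for large $N$, with $A=C(N/n)^d$ and $C$ independent of $H$. Set
$$\rho_k=2^{-k}c_T(n/N)^\kappa,\qquad\ell_k=\Big\lfloor\frac n{32(k+1)^2}\Big\rfloor,\qquad R_0=n,\quad R_{k+1}=R_k-8\ell_k .$$
Then $R_k\ge n/2$ for all $k$.

Suppose that $|W\cap Q_{R_k}|\le\rho_kn^d$ and $\rho_k\ge n^{-d}$. Then $k\le d\log_2n$, so $\ell_k\ge\sqrt n$. Lemma 4.2 gives
$$|W\cap Q_{R_{k+1}}|\le CT\,c_T^\beta\,(k+1)^62^{-k\beta}\rho_kn^d\le\rho_{k+1}n^d,$$
provided $c_T$ is small.

So if $|W\cap Q_n|\le\rho_0n^d$, we can iterate until $\rho_kn^d<1$. Then $Q_{R_k}$ is dry, which contradicts $x_0\in W$. ∎

### 4.2. Estimates in time

**Lemma 4.4.** *For $0\le t'<t\le T$,*
$$M(N^2t)-M(N^2t')\le C_T\big(\sqrt{t-t'}+N^{-1}\big)N^d,\qquad D(N^2t)\le C_T\,t^{-1}N^{d-2}.$$

*Proof.* Let $1\le\ell\le N$ and $\varphi=(1-\operatorname{dist}(\cdot,K_N)/\ell)^+$. Summation by parts and Lemma 2.2(3) give
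$$D\le\sum_{x\notin K_N}\varphi\,\partial_tm+D^{1/2}\|\nabla\varphi\|_2 .$$
At most $CN^{d-1}\ell$ sites outside $K_N$ are within distance $\ell+1$ of it. Absorbing $D^{1/2}$ and integrating in time, we get $M(N^2t)\le CN^{d-1}(\ell+N^2t/\ell)$.

The choice $\ell=1\vee N(\sqrt t\wedge1)$ proves the first bound for $t'=0$. Both claims follow because $M$ is concave and $M(0)=0$. ∎

**Corollary 4.5.** *There is a constant $H_T$ such that almost surely $W_{N^2T}\subset\Lambda_{H_TN}$ for large $N$.*

*Proof.* Lemma 4.4 gives $|W_{N^2T}|\le C_TN^d$. Suppose the droplet leaves $\Lambda_{HN}$. An uphill path then provides at least $H/3-C$ disjoint cubes of radius $N$ centered at wet sites of $\Lambda_{HN}$. Each contains at least $c_TN^d$ wet sites, which is impossible for large $H$. ∎

### 4.3. Proof of Theorem 2.5

Part 1 is Proposition 4.3 combined with Corollary 4.5.

For part 2, every lattice line parallel to $e_1$ that meets $K_N$ also meets $\Gamma_r$. Hence $|\Gamma_r|\ge cN^{d-1}$. By (3.1), (3.3) and Lemma 4.4, the fraction of points of $\Gamma_r$ that are not $r$-quiet is $O(r^{2d+1}/N)$. This is less than $N^{-1/2}$ for large $N$.

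Let $y\in\Gamma_r$ be $r$-quiet, and write $h=h_r(y)$, $\eta=r^{-a}$. By (G2), the dry cube $\Lambda_r(y)$ meets $\mathcal C_{s_c+\eta}$. Lemma 3.3 therefore forces $h<s_c+2\eta<1$, and so $\Lambda_{2r}(y)$ misses $K_N$.

Consequently the uphill path from any wet site of $\Lambda_{2r}(y)$ reaches $\partial\Lambda_{2r}(y)$, and it is $h$-open until it does. Now (G5) gives the volume bound. One such path starts on $\partial\Lambda_{r+1}(y)$, so (G1) gives $h>s_c-\eta$.

For part 3, take $r=\lfloor N^{1/(4d+4)}\rfloor$, a point $y$ as above, and a wet site $x\in\partial\Lambda_{r+1}(y)$. Suppose a closed convex set $P$ is within Hausdorff distance $\lambda$ of $W$, where $1\le\lambda\le r/8$.

Since $K_N\subset W\subset\Lambda_{H_TN}$, the set $P$ contains a ball of radius $cN$ and has diameter $O(N)$. Shrinking this ball toward a point of $P$ near $x$, we find a ball in $P$ of radius comparable to $r$, lying within distance $3r/8$ of $x$. It is covered by the $\lambda$-neighborhood of $W\cap\Lambda_{2r}(y)$. Thus $r^d\le C_T\lambda^dr^{d-b}$, and $\lambda\ge N^c$. ∎

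## 5. Convergence of the pressures

From now on we fix an environment in a set of full probability. On this set we require (3.1), the results of Section 4 for all integer $T$, the equality $\mathcal C_{s_c}=\emptyset$, and the countably many instances of the ergodic theorem used below.

Let $r=\lfloor N^{1/(4d+4)}\rfloor$ and $\eta=r^{-a}$. We work with the local maximal pressure
$$U^N(x,t)=s_c\vee h_r(\lfloor Nx\rfloor),\quad\text{evaluated at time }N^2t.$$
It is nondecreasing in $t$ and equals $1$ on $K$. For $t\le T$ it equals $s_c$ outside a fixed bounded set.

Call $x\in\mathbb R^d$ *quiet* if $\lfloor Nx\rfloor$ is $r$-quiet. For each $t>0$, (3.1), (3.3) and Lemma 4.4 show that the non-quiet points of any bounded set have measure tending to zero.

**Lemma 5.1.** *For each $t>0$, the functions $U^N(\cdot,t)-s_c$ are precompact in $L^1(\mathbb R^d)$.*

*Proof.* Fix $k\ge r_0$ and $H$. Lemmas 3.4 and 4.4 give $\sum_{\Lambda_{HN}}|\nabla G_k|=O(N^{d/2}D^{1/2})=O(N^{d-1})$. So the functions $G_k^N$ are bounded in $BV_{\rm loc}$, hence precompact in $L^1_{\rm loc}$.

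For large $N$, (3.5) gives $|G_k^N-(U^N-s_c)|\le k^{-a}+\eta$ at quiet points. Since $k$ is arbitrary, the sequence $U^N-s_c$ is totally bounded. ∎

**Lemma 5.2.** *Fix $t>0$, and suppose $U^N(\cdot,t)-v\to0$ in $L^1$ along a subsequence. Then at time $N^2t$, along this subsequence:*

- *$\mathbf 1_W^N\,(u^N-v)\to0$ in $L^1(\mathbb R^d)$;*
- *on $\mathbb R^d\setminus K$, the functions $\mathbf 1_W^N$, $m^N$ and $\mathbf 1\{\lfloor Nx\rfloor\in\mathcal C_{v(x)}\}$ differ by $o(1)$ in $L^1$, and they converge weakly to $\theta(v)$.*

*Proof.* It suffices to work in a bounded subset of $\mathbb R^d\setminus K$. Fix a rational $\varepsilon>0$, and split this subset into the pieces $B_j=\{j\varepsilon\le v<(j+1)\varepsilon\}$. Outside a set of measure $o(1)$, a point $x\in B_j$ is quiet, satisfies $|U^N-v|<\varepsilon/2$, and has $\operatorname{dist}(\lfloor Nx\rfloor,K_N)>2r$. For such $x$ and large $N$ we have two implications.

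- If $\lfloor Nx\rfloor\in\mathcal C_{(j-1)\varepsilon}$, then $(j-1)\varepsilon>s_c$ and Lemma 3.3 applies. So the pore is full and $|u^N-v|<\varepsilon$.
- If $\lfloor Nx\rfloor$ is wet, its uphill path joins it to distance $r$ by $(j+2)\varepsilon$-open edges.

Fix $k$. At these points, all three functions lie between the indicator of $\mathcal C_{(j-1)\varepsilon}$ and the indicator of having a $(j+2)\varepsilon$-open path to distance $k$. By the ergodic theorem, these two indicators converge weakly to their means. The first mean is $\theta((j-1)\varepsilon)$, and the second tends to $\theta((j+2)\varepsilon)$ as $k\to\infty$. Since $\theta$ is uniformly continuous, letting $\varepsilon\to0$ proves both claims. ∎

**Proposition 5.3.** *Every subsequence has a further subsequence along which $U^N(\cdot,t)-\bar u(\cdot,t)\to0$ in $L^1$ for all $t>0$, for some function $\bar u$. The map $t\mapsto\theta(\bar u(\cdot,t))$ is continuous into $L^1(\mathbb R^d\setminus K)$ and tends to $0$ as $t\to0$.*

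*Proof.* Lemma 5.1 gives limits at all rational times, and they are nondecreasing in $t$. By Lemmas 4.4 and 5.2, for rational $t'<t\le T$,
$$\int_{K^c}\big[\theta(\bar u(\cdot,t))-\theta(\bar u(\cdot,t'))\big]\le C_T\sqrt{t-t'},\qquad\int_{K^c}\theta(\bar u(\cdot,t))\le C_T\sqrt t .$$
Since $\theta$ is strictly increasing on $[s_c,1]$, the left and right limits of $\bar u$ along the rationals agree almost everywhere, at every $t>0$. They define $\bar u(\cdot,t)$. Monotonicity of $U^N$ in time gives convergence at $t$. ∎

## 6. Homogenization

### 6.1. The limit equation

Let $\bar u$ be a limit given by Proposition 5.3. Proposition 7.1 below shows that $NJ^N(\cdot,N^2t)\rightharpoonup\nabla\Phi(\bar u(\cdot,t))$ in $L^2$ for each $t>0$. Moreover
$$\int_0^T\|NJ^N(\cdot,N^2t)\|_{L^2}^2\,dt\le N^{-d}M(N^2T)\le C_T.\tag{6.1}$$
By Fatou's lemma, $\Phi(\bar u)\in L^2(0,T;H^1)$.

Let $\varphi\in C_c^\infty(\mathbb R^d\setminus K)$ and $\varphi_N=\varphi(\cdot/N)$. Equation (1.1) gives
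$$N^{-d}\sum\varphi_N\,m(\cdot,N^2t)=-\int_0^tN^{-d}\sum NJ(\cdot,N^2t')\cdot N\nabla\varphi_N\,dt' .$$
The left side converges by Lemma 5.2. The integrand on the right converges for each $t'>0$, and it is bounded in $L^2(dt')$ by (6.1). In the limit we obtain (2.2). So $\bar u$ is a weak solution.

For uniqueness we use Oleinik's test function [Va, §5.3]. Given two weak solutions, let $z(t)=\int_0^t(\Phi(\bar u_1)-\Phi(\bar u_2))\,dt'$. For almost every $t$, the function $\partial_tz\in H^1$ vanishes on the Lipschitz set $K$, so it belongs to $H_0^1(\mathbb R^d\setminus K)$. Using it in (2.2) gives
$$\frac12\frac d{dt}\int|\nabla z|^2=-\int\big(\theta(\bar u_1)-\theta(\bar u_2)\big)\big(\Phi(\bar u_1)-\Phi(\bar u_2)\big)\le0 .$$
Thus $\nabla z=0$. By (2.2), $\theta(\bar u_1)=\theta(\bar u_2)$ at every time, and hence $\bar u_1=\bar u_2$.

### 6.2. Proof of Theorem 2.4

By uniqueness, $\bar u$ is deterministic and the whole sequence converges. Parts 2 and 3 now follow from Lemma 5.2 and Proposition 7.1.

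For part 1, consider the measures
$$\nu_t^N=N^{-d}\sum_{x\in W_{N^2t}}\delta_{x/N},\qquad\nu_t=\big(\mathbf 1_K+\theta(\bar u(\cdot,t))\mathbf 1_{K^c}\big)dx,\qquad\nu_0=\mathbf 1_K\,dx.$$
Their supports are $N^{-1}W_{N^2t}$ and $\Omega_t$. For each $t$ we have $\nu^N_t\rightharpoonup\nu_t$. Since $\nu^N_t$ is monotone in $t$ and $\nu_t$ is continuous in $t$, it follows that $\nu^N_{t_N}\rightharpoonup\nu_t$ whenever $t_N\to t$ in $[0,T]$.

Weak convergence shows that each point of $\Omega_t$ is a limit of rescaled wet sites. Conversely, let $x$ be a subsequential limit of rescaled wet sites. By Theorem 2.5(1), $\nu_t$ gives mass at least $c_T\lambda^{d+\kappa}$ to the closed cube of radius $\lambda\le1$ about $x$. So $x\in\Omega_t$. With Corollary 4.5, this proves that $N^{-1}W_{N^2t_N}\to\Omega_t$ in Hausdorff distance.

We have also shown that every $\nu_t$ satisfies this lower bound at all points of its support. The same argument applied to $\nu_{t_N}$ then gives $\Omega_{t_N}\to\Omega_t$. Since the sequence $t_N$ was arbitrary, the convergence is uniform on $[0,T]$. ∎

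## 7. Linear homogenization, level by level

We split the flux into thin bands of pressure, and apply Tartar's method of oscillating test functions [JKO] to each band.

Let $\psi^s$ be the element of least norm in the $L^2(\mathbb P)$ closure of the fields $\mathbf 1_{\{\tau<s\}}(e_1+\nabla w)$ appearing in (2.1). It is stationary and divergence free, and $\mathbb E|\psi^s|^2=\sigma(s)$.

On a finite cluster $\psi^s$ is also a gradient, so it vanishes there. Thus $\psi^s$ is supported on the $s$-open edges of $\mathcal C_s$. In particular $\psi^s=0$ for $s\le s_c$.

Let $s\le s'$. Since $\psi^s$ is orthogonal to every $\nabla w$, we have $\mathbb E[\psi^s\cdot\psi^{s'}]=\mathbb E\psi^s_1$. Using this also with $s'=s$, together with reflection symmetry, we get
$$\mathbb E\psi^s=\sigma(s)e_1,\qquad\mathbb E|\psi^{s'}-\psi^s|^2=\sigma(s')-\sigma(s).\tag{7.1}$$

**Proposition 7.1.** *Fix $t>0$, and suppose $U^N(\cdot,t)-v\to0$ in $L^1$ along a subsequence. Then $NJ^N(\cdot,N^2t)\rightharpoonup\nabla\Phi(v)$ in $L^2(\mathbb R^d)$ along it.*

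*Proof.* Fix $\varphi\in C_c^\infty(\mathbb R^d)$. Constants may now depend on $\varphi$ and $t$. Since $D\le CN^{d-2}$, the fields $NJ^N$ are bounded in $L^2$. Write $\langle f\rangle=N^{1-d}\sum\varphi_Nf$. By symmetry it suffices to show that $\langle J_1\rangle\to-\int\Phi(v)\partial_1\varphi$.

Let $I=[s,s']\subset[0,1]$ have rational endpoints.

*Step 1.* By Lemma 2.2(2), the divergence of $J^I$ has $\ell^1$ norm at most $4D$. For a bounded stationary $w$, summation by parts gives
$$|\langle J^I\cdot\nabla w\rangle|\le C\|w\|_\infty N^{1-d}\big(D+N^{d/2-1}D^{1/2}\big)\to0 .$$
The field $J^I$ is supported on $s'$-open edges. Approximate $\psi^{s'}$ in $L^2(\mathbb P)$ by a sequence of fields $\mathbf 1_{\{\tau<s'\}}(e_1+\nabla w)$. Cauchy–Schwarz and the ergodic theorem then give
$$\langle J_1^I\rangle=\langle J^I\cdot\psi^{s'}\rangle+o(1).$$

*Step 2.* On $s$-open edges, $J^I=\nabla g_I(u)$. Since $\psi^s$ is divergence free,
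$$\langle J^I\cdot\psi^s\rangle=-N^{1-d}\sum_{x,i}g_I(u(x+e_i))\,\psi_i^s(x)\,\nabla_i\varphi_N(x).$$
If $\psi^s_i(x)\ne0$, then $s>s_c$ and $x+e_i\in\mathcal C_s$. At quiet points, (3.5) lets us replace $g_I(u(x+e_i))$ by $g_I(U^N)$ with an error of at most $\eta$. The non-quiet points contribute $o(1)$, by Cauchy–Schwarz. By (7.1) and the ergodic theorem,
$$\langle J^I\cdot\psi^s\rangle\to-\sigma(s)\int g_I(v)\,\partial_1\varphi .$$

*Step 3.* The field $\psi^{s'}-\psi^s$ is supported on edges of $\mathcal C_{s'}$, so we may assume $s'>s_c$. Consider such an edge at a quiet point. If $U^N<s$, both of its pressures are below $s$. If $U^N>s'+\eta$, both are above $s'$, by Lemma 3.3. In either case $J^I=0$.

So, after rescaling, $\varphi_NJ^I\cdot(\psi^{s'}-\psi^s)$ is supported in $B_I=\{v\in I\}\cap\operatorname{supp}\varphi$, up to a set of measure $o(1)$. The rescaled functions $|\psi^{s'}-\psi^s|^2$ converge weakly in $L^1_{\rm loc}$, so they are equi-integrable. Lemma 2.2(3) and (7.1) now give
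$$\limsup_N\big|\langle J^I\cdot(\psi^{s'}-\psi^s)\rangle\big|\le C|I|^{1/2}\big(\sigma(s')-\sigma(s)\big)^{1/2}|B_I|^{1/2}.$$

*Step 4.* Sum over the bands $I_k=[\frac kn,\frac{k+1}n]$, $0\le k<n$, for which $\sum_kJ^{I_k}=J$. By Cauchy–Schwarz, the errors from Step 3 add up to at most $Cn^{-1/2}$. Since $\sigma$ is monotone and bounded, $\sum_k\sigma(k/n)g_{I_k}\to\Phi$ uniformly. Letting $n\to\infty$ finishes the proof. ∎

## Appendix A. Near-critical percolation estimates

We deduce Proposition 3.1 from Theorem 2.1. The techniques are known: the differential inequality of Duminil-Copin and Tassion [DT], the reflection argument in Cerf [Ce], the sprinkling of Benjamini and Tassion [BT], and an exploration like that in [CMT].

We use two classical facts. First, by [DT], for every finite $S\ni0$,
$$\sum_{x\in S,\ y\notin S,\ x\sim y}\mathbb P_{p_c}(0\leftrightarrow x\text{ in }S)\ge1.\tag{A.1}$$
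Second, let $f_p(n)$ be the probability that $0$ is connected to $\ell^1$-distance $n$. Menshikov's inequality [Gr, §5.2] states that for $p<p'$,
$$f_p(n)\le f_{p'}(n)\exp\Big(-(p'-p)\Big[\frac n{\sum_{i=0}^nf_{p'}(i)}-1\Big]\Big).\tag{A.2}$$

**Lemma A.1.** *For small $\eta>0$ and all $\ell\ge1$:*

1. *The probability of an $(s_c-\eta)$-open path from $0$ to $\partial\Lambda_\ell$ is at most $C\exp(-c\eta\ell^\alpha)$.*
2. *$\mathbb P(\mathcal C_{s_c+\eta}\cap\Lambda_\ell=\emptyset)\le\exp(-c\eta\ell^\alpha)$.*
3. *Each face of $\Lambda_\ell$ has a point $z$ with $\mathbb P_{p_c}(0\leftrightarrow z\text{ in }\Lambda_\ell)\ge c\ell^{1-d}$.*
4. *$\mathbb P_{p_c}(0\leftrightarrow y\text{ in }\Lambda_{2\ell})\ge c\ell^{-2d^2}$ for all $y\in\Lambda_\ell$.*

*Proof.* Part 1 follows from (A.2) with $p'=p_c$ and Theorem 2.1.

For part 2, let $S\supset\Lambda_\ell$. Consider a path from $0$ to a site $x$ appearing in (A.1). Its part before the first visit to $\partial\Lambda_\ell$ uses edges inside $\Lambda_\ell$, and its part after the last visit to $\Lambda_\ell$ uses none. By independence and monotonicity,
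$$\sum_{x\in S,\ y\notin S,\ x\sim y}\mathbb P_p(\Lambda_\ell\leftrightarrow x\text{ in }S)\ge\frac1{\pi(\ell)}\qquad(p\ge p_c).$$
For $n>\ell$, let $F(p)=\mathbb P_p(\Lambda_\ell\not\leftrightarrow\partial\Lambda_n)$, and let $\mathcal S$ be the set of sites of $\Lambda_n$ not connected to $\partial\Lambda_n$. The event $\{\mathcal S=S\}$ is independent of the edges inside $S$. On this event, with $S\supset\Lambda_\ell$, a boundary edge $xy$ of $S$ is pivotal whenever $\Lambda_\ell\leftrightarrow x$ in $S$. Russo's formula gives $-F'\ge F/\pi(\ell)$. Integrate from $p_c$ and let $n\to\infty$.

Part 3 follows from (A.1) with $S=\Lambda_\ell$, and symmetry.

For part 4, reflect the event in part 3 across the face containing $z$. By Harris' inequality, $0$ is joined to $2ke_i$ in $\Lambda_k\cup\Lambda_k(2ke_i)$ with probability at least $ck^{2-2d}$. Join $0$ to $y$ by at most $d$ such connections and $d$ single edges. ∎

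**Lemma A.2.** *Let $L$ be large and $\ell=\lfloor L^{1/(4d^2+5)}\rfloor$. Let $\eta\ge\ell^{-\alpha/2}$ be small, and put $s_1=s_c+\eta/2$, $s_2=s_c+\eta$. With probability at least $1-e^{-L^c}$:*

- *$\mathcal C_{s_1}$ meets $\Lambda_\ell(y)$ for every $y\in\Lambda_{3L}$;*
- *all sites of $\Lambda_{2L}$ that are $s_1$-connected to $\partial\Lambda_{4L}$ are $s_2$-connected to one another in $\Lambda_{4L}$.*

*Proof.* The first claim follows from Lemma A.1(2).

Let $Y$ be the set of sites that are $s_1$-connected to $\partial\Lambda_{4L}$ in $\Lambda_{4L}$. Condition on $Y$ and on the $s_1$-states of the edges of $\Lambda_{4L}$ touching it. We may assume that $Y$ meets $\Lambda_\ell(y)$ for all $y\in\Lambda_{3L}$.

Under the conditional law $\mathbb P'$, the $s_2$-states of the edges are independent. Edges not touching $Y$ keep their original law, and every edge is $s_2$-open with probability at least $c\eta$. Connections below are $s_2$-open.

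*One shell.* Let $2L\le k\le3L$ and $\Sigma=\partial\Lambda_k+\Lambda_{2\ell}$. Suppose $Y=Y_1\sqcup Y_2$, with both parts meeting $\partial\Lambda_k$. Put $P_i(x)=\mathbb P'(x\leftrightarrow Y_i\text{ in }\Sigma)$.

Apply Lemma A.1(4) to $x\in\partial\Lambda_k$ and a point of $Y\cap\Lambda_\ell(x)$. Stop the path just before it first meets $Y$, and then open one more edge. This gives
$$\max(P_1(x),P_2(x))\ge\xi:=c\eta\ell^{-2d^2}.$$
The layer $\partial\Lambda_k$ is connected and meets both parts. So it contains equal or adjacent sites $x,x'$ with $P_1(x)\ge\xi$ and $P_2(x')\ge\xi$. By Harris' inequality,
$$\mathbb P'(Y_1\leftrightarrow Y_2\text{ in }\Sigma)\ge c\eta\xi^2\ge c\ell^{-4d^2-2}.\tag{A.3}$$

*Halving.* Let $i_0=\lceil\log_2|\Lambda_{4L}|\rceil$, and $R_i=3L-i\lfloor L/i_0\rfloor$ for $0\le i\le i_0$. At stage $i$, reveal the $s_2$-states of the edges inside $\Lambda_{4L}\setminus\Lambda_{R_i}$. Divide $Y$ into classes according to connectivity through the revealed $s_2$-open edges and the $s_1$-open edges of $Y$. Let $n_i$ be the number of classes that meet $\Lambda_{R_i}$.

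Suppose at least two classes of stage $i$ meet $\Lambda_{R_{i+1}}$, and let $Y_1$ be one of them. Then both $Y_1$ and $Y\setminus Y_1$ cross the annulus $\Lambda_{R_i}\setminus\Lambda_{R_{i+1}}$. This annulus contains at least $cL/(\ell\log L)$ disjoint unrevealed shells $\Sigma$. By (A.3), $Y_1$ joins another class inside the annulus, except with probability $e^{-\ell}$.

Take a union bound over classes and stages. Outside the exceptional event, $n_{i+1}\le\max(1,n_i/2)$ for every $i$. Hence $n_{i_0}\le1$. Since $R_{i_0}\ge2L$, the lemma follows. ∎

**Lemma A.3.** *Let $L$ be large and $n\ge L^{d+1}$. With probability at least $1-e^{-cL}$, the following holds for all $s\ge s_c$ at once. If $0$ is $s$-connected to $\partial\Lambda_n$, then it is $s$-connected in $\Lambda_n$ to a site $z$ that is $s_c$-connected to $\partial\Lambda_{4L}(z)$.*

*Proof.* Let $k_j=j(8L+2)$, $j\geq1$. Among the paths from $0$ to $\partial\Lambda_{k_j}$ in $\Lambda_{k_j}$, choose one that minimizes the largest threshold, breaking ties by a fixed rule. Its endpoint $y_j$ is determined by the thresholds in $\Lambda_{k_j}$. For every $s$, if $0$ is $s$-connected to $\partial\Lambda_{k_j}$, then it is $s$-connected to $y_j$ in $\Lambda_{k_j}$.

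Let $z_j$ be a neighbor of $y_j$ outside $\Lambda_{k_j}$. By Lemma A.1(3), there is a cube of radius $4L$ in $\Lambda_{k_{j+1}}\setminus\Lambda_{k_j}$, with $z_j$ on one face, inside which $z_j$ is $s_c$-connected to the center with probability at least $cL^{1-d}$.

Call attempt $j$ a success if this connection occurs and $y_jz_j$ is $s_c$-open. Given the thresholds in $\Lambda_{k_j}$, success has probability at least $cL^{1-d}$, and it is determined by the thresholds in $\Lambda_{k_{j+1}}$. There are at least $cL^d$ attempts inside $\Lambda_n$, and one success suffices. ∎

*Proof of Proposition 3.1.* It suffices to show that for large $r$, properties (G1)–(G5) hold at $x=0$ with probability at least $1-e^{-r^c}$. We then let $X(x)$ be the least integer, not below $r_0$, from which they hold at $x$ at every scale.

Put $n=\lfloor r^{1/(8d)}\rfloor$ and $L=\lfloor n^{1/(d+1)}\rfloor$, and let $\ell$ be as in Lemma A.2. Choose $a\le\alpha/2$ so small that $\eta=r^{-a}\ge\ell^{-\alpha/2}$ for large $r$. Lemma A.1(1) and a union bound give (G1).

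We may assume that the events of Lemmas A.2 and A.3 hold around every site of $\Lambda_{5r}$. This gives (G2). For each such site $y$, choose $y^*\in\mathcal C_{s_1}\cap\Lambda_\ell(y)$. The points chosen for neighboring sites are $s_2$-connected in $\Lambda_{4L}(y)$. A site $z$ as in Lemma A.3 is $s_2$-connected to $z^*$ in $\Lambda_{4L}(z)$. Hence:

$(*)$ *If $s\ge s_c+\eta$ and $y\in\Lambda_{4r}$ is $s$-connected to $\partial\Lambda_n(y)$, then $y$ is $s$-connected to $0^*$ in $\Lambda_{5r}$. In particular $y\in\mathcal C_s$.*

This proves (G3).

For (G4), let $\delta=r^{-1/2}$. Fix $y\in\Lambda_{4r}$ and an integer $0\le j\le1/\delta$. The number of edges of $\Lambda_{n^2}(y)$ with $\tau\in[j\delta,(j+3)\delta)$ is binomial, with mean at most $Cn^{2d}\delta\le\frac12$. It is therefore less than $n/4$, except with probability $2^{-n/4}$. Assume this for all $y$ and $j$.

A path as in (G4) contains a subpath from some $y$ to $\partial\Lambda_{n^2}(y)$ inside $\Lambda_{n^2}(y)$. Delete from it the edges with $\tau\in[s,s+2\delta)$. There are fewer than $n/4$ of them, so one of the remaining $s$-open pieces has endpoints at distance at least $n$. By $(*)$, that piece lies in $\mathcal C_s$.

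For (G5), let $k=\lfloor\eta^{-1/(2d)}\rfloor\le r^{1/8}$. A given site is $(s_c+2\eta)$-connected to distance $k$ with probability at most $\pi(k)+Ck^d\eta\le Ck^{-\alpha}$. These events are independent within each residue class modulo $2k+1$.

By Hoeffding's inequality, at most $Ck^{-\alpha}r^d$ of them occur in $\Lambda_{2r}$, except with probability $Ck^d\exp(-ck^{-2}(r/k)^d)$. At most $Ckr^{d-1}$ further sites lie within distance $k$ of $\partial\Lambda_{2r}$. This gives (G5) for small $b>0$. ∎

## References

[AD] S. Armstrong, P. Dario, *Elliptic regularity and quantitative homogenization on percolation clusters*, Comm. Pure Appl. Math. 71 (2018).

[Ba] M. Barlow, *Random walks on supercritical percolation clusters*, Ann. Probab. 32 (2004).

[BT] I. Benjamini, V. Tassion, *Homogenization via sprinkling*, Ann. Inst. H. Poincaré Probab. Statist. 53 (2017).

[CCN] J. Chayes, L. Chayes, C. Newman, *The stochastic geometry of invasion percolation*, Comm. Math. Phys. 101 (1985).

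[Ce] R. Cerf, *A lower bound on the two-arms exponent for critical percolation on the lattice*, Ann. Probab. 43 (2015).

[CMT] D. Contreras, S. Martineau, V. Tassion, *Supercritical percolation on graphs of polynomial growth*, Duke Math. J. 173 (2024).

[dGG] P.-G. de Gennes, E. Guyon, *Lois générales pour l'injection d'un fluide dans un milieu poreux aléatoire*, J. Mécanique 17 (1978).

[DLYY] H. Duminil-Copin, C. Lucas, A. Yadin, A. Yehudayoff, *Containing internal diffusion limited aggregation*, Electron. Commun. Probab. 18 (2013).

[DMP] C. J. van Duijn, A. Mikelić, I. S. Pop, *Effective equations for two-phase flow with trapping on the micro scale*, SIAM J. Appl. Math. 62 (2002).

[DT] H. Duminil-Copin, V. Tassion, *A new proof of the sharpness of the phase transition for Bernoulli percolation on $\mathbb Z^d$*, Enseign. Math. 62 (2016).

[Fe] Y. Feng, *Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher*, arXiv:2612.24674 (2026).

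[FH] R. Fitzner, R. van der Hofstad, *Mean-field behavior for nearest-neighbor percolation in $d>10$*, Electron. J. Probab. 22 (2017).

[GK] N. Guillen, I. Kim, *Quasistatic droplet percolation*, arXiv:1303.1736 (2013).

[Gr] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.

[JKO] V. Jikov, S. Kozlov, O. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.

[KM] I. Kim, A. Mellet, *Homogenization of a Hele-Shaw problem in periodic and random media*, Arch. Ration. Mech. Anal. 194 (2009).

[KN] G. Kozma, A. Nachmias, *Arm exponents in high dimensional percolation*, J. Amer. Math. Soc. 24 (2011).

[La] C.-H. Lam, *Fluid invasion in porous media: viscous gradient percolation*, Phys. Rev. Lett. 92 (2004).

[LSD] R. Larson, L. Scriven, H. Davis, *Percolation theory of two phase flow in porous media*, Chem. Eng. Sci. 36 (1981).

[LTZ] R. Lenormand, E. Touboul, C. Zarcone, *Numerical models and experiments on immiscible displacements in porous media*, J. Fluid Mech. 189 (1988).

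[No] P. Nolin, *Critical exponents of planar gradient percolation*, Ann. Probab. 36 (2008).

[Sch] B. Schweizer, *Homogenization of degenerate two-phase flow equations with oil trapping*, SIAM J. Math. Anal. 39 (2008).

[Sh] E. Shellef, *IDLA on the supercritical percolation cluster*, Electron. J. Probab. 15 (2010).

[Va] J. L. Vázquez, *The Porous Medium Equation*, Oxford University Press, 2007.

[Wi] D. Wilkinson, *Percolation effects in immiscible displacement*, Phys. Rev. A 34 (1986).

[XYS] B. Xu, Y. Yortsos, D. Salin, *Invasion percolation with viscous forces*, Phys. Rev. E 57 (1998).
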